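\documentclass[preprint,aps]{revtex4-2}
\usepackage{amsmath}
\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\br}{{\bf r}}
\newcommand{\bR}{{\bf R}}
\begin{document}

\title{{\it Ab initio} molecular dynamics via finite range density functionals
with optimal error bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A density functional of finite range $D$ is constructed for the sum of the
kinetic and nonlocal pseudopotential energies.
It is shown to exceed the Kohn-Sham value by at most $O(D^{-2})$ per electron,
for every density and with no assumption of an energy gap.
On a mesh it is evaluated by an explicit recursion, at a cost linear in the
number of atoms.
An extension which includes exchange and correlation reproduces the exact
ensemble functional to $O(D^{-1})$.
Both exponents are proved to be the best possible for functionals of range $D$.
Bounds follow for Born-Oppenheimer surfaces, bondlengths and free energies.
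All results are analytical.
\end{abstract}

\maketitle

\section{Introduction}

Molecular dynamics (MD) with forces from density functional theory
\cite{hk,ks,cp} is limited in size by the Kohn-Sham (KS) orbitals, whose cost
grows as the cube of the number of atoms $N_a$.
The orbital free method (OFM) varies the density $\rho$ alone \cite{pear,rev}.
To reproduce a KS Born-Oppenheimer (BO) surface, it must express two
quantities through $\rho$:
\begin{enumerate}
\item the kinetic energy, and
\item the energy of the nonlocal part of the pseudopotential.
\end{enumerate}
Shah, Nehete and Kanhere \cite{snk} treated the second by letting the
pseudopotential act on $\sqrt\rho$ as if it were an orbital.
With this {\it ad hoc} rule they obtained the bondlengths of Na$_2$, Mg$_2$
and Mg$_3$ within about 2\% of the KS values.
Later work has introduced angular momentum dependent on-site terms \cite{ke}
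and a model density matrix with two fitted parameters \cite{xu}.
The latter is accurate for Li and Mg, but errs by more than 0.4 eV per atom for
simple cubic Be.
Recent local pseudopotentials built from nonlocal ones give qualitative
accuracy for transition metals \cite{rios}, and kinetic functionals are now
also learned from data \cite{ml}.

These developments leave three questions open.
Firstly, as far as we know, none of these schemes has an error bound, or a
parameter which provably drives the error to zero.
Secondly, the bounds available elsewhere need restrictive hypotheses.
The analysis \cite{chen} of the divide and conquer method \cite{yang} assumes a
gap in the system and in its subsystems, and the rigorous estimates on the
local density approximation \cite{lls,cl} are useful only for slowly varying
densities.
Thirdly, the principle of nearsightedness \cite{kohn} concerns the response to
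a potential. It does not say over what distance a functional must sample the
{\it density} to reach a given accuracy.

We answer these questions as follows.
\begin{enumerate}
\item We replace the rule of Ref.~\cite{snk} by a functional of range $D$ with
no fitted parameter. It is an upper bound to the KS energy, with an error of
at most $O(D^{-2})$ per electron for all densities.
\item We extend it to the exact interacting functional, with error $O(D^{-1})$.
\item We prove that no functional of range $D$ improves either exponent.
\end{enumerate}
The functionals are constrained searches \cite{levy} carried out in overlapping
windows.
Overlapping fragments occur in divide and conquer and partition methods
\cite{yang,part}, and trial states assembled with a partition of unity are a
standard device of semiclassical analysis \cite{ss}.
For the Coulomb interaction we use the Graf-Schenker tiling \cite{gs}, which
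was brought into density functional theory by Lewin, Lieb and Seiringer
(see Ref.~\cite{lls}).
Our contribution is a choice of window problem which bounds the global
functional from both sides at an arbitrary density, together with the matching
lower bounds.

Section II defines the functionals and the dynamics.
Section III derives the error bounds and their consequences.

\section{Formalism and Computational details}

\subsection{Total Energy Calculation}

We use atomic units and consider $N_e$ electrons and ions at $\bR_n$.
The kinetic energy and the nonlocal pseudopotential are collected in
\begin{equation}
 h=-\tfrac12\nabla^2+\sum_n W_n .
\end{equation}
Each $W_n$ is Hermitian, acts within the ball $B_n$ of radius $r_c$ about
$\bR_n$, and has norm at most $w$. No point lies in more than $m$ balls.
This covers separable pseudopotentials and the semilocal ones of
Ref.~\cite{snk}, cut off at $r_c$.
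Densities are always assumed to have $\int|\nabla\sqrt\rho|^2<\infty$, and
density matrices $\gamma$, which include spin, to have finite trace and kinetic
energy.
The KS energy, with fractional occupations allowed, is the minimum over $\rho$
of
\begin{equation}
 E[\rho,\{\bR_n\}]=F[\rho]+E_{xc}[\rho]+E_c[\rho]+E_{ext}[\rho,\{\bR_n\}]+E_{ii},
 \label{etot}
\end{equation}
where $E_{xc}$ is any chosen exchange-correlation functional, $E_c$ is the
Hartree energy, $E_{ext}$ is the energy of the local pseudopotential, $E_{ii}$
is the ion-ion energy, and
\begin{equation}
 F[\rho]=\inf\{\Tr h\gamma:\ 0\le\gamma\le1,\ \rho_\gamma=\rho\}.
 \label{F}
\end{equation}
Inserting $|\sqrt\rho\rangle\langle\sqrt\rho|$ for $\gamma$ gives the
Weizs\"acker energy $T_W=\frac12\int|\nabla\sqrt\rho|^2$ plus the nonlocal
energy of Ref.~\cite{snk}.
For $N_e>2$ this matrix violates the Pauli principle.

We say that a functional has {\it range} $D$ if it is a sum or integral of
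terms, each depending on $\rho$ only within a set of diameter at most $D$.
To construct one, choose a length $\ell$, let $c(t)=\cos(\pi t/2)$ for
$|t|\le1$ and zero otherwise, and put
\begin{equation}
 \chi_j(\br)=\prod_{i=1}^3c(x_i/\ell-j_i),\qquad \sum_j\chi_j^2=1,
\end{equation}
where $j$ runs over triples of integers.
The support $\Omega_j$ of $\chi_j$ is a cube of side $2\ell$.
The system may be isolated, or placed in a periodic cell whose sides are
multiples of $\ell$ larger than $2\ell$.
We replace $F$ in Eq.~(\ref{etot}) by
\begin{equation}
 F_\ell[\rho]=\sum_jf_j,\qquad
 f_j=\inf\{\Tr h\chi_j\gamma\chi_j:\ 0\le\gamma\le1,\
 \rho_\gamma=\rho\ \hbox{on}\ \Omega_j\}.
 \label{Fl}
\end{equation}
The term $f_j$ involves only the density in $\Omega_j$ and the ions whose cores
meet $\Omega_j$. Thus $F_\ell$ has range $2\sqrt3\,\ell$.
Note that the weight $\chi_j$ enters the energy but not the constraints.

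Exchange and correlation can be included in the same way, for an isolated
system of any size.
Let $\Gamma$ be an ensemble of many-electron states, not necessarily of one
particle number \cite{pplb}, with finite kinetic and repulsion energies.
Let $\gamma_\Gamma$, $\rho_\Gamma$ and $\rho_{2,\Gamma}$ be its density matrix,
density and pair density, and write
\begin{equation}
 I_\Gamma[K]=\frac12\iint K(\br,\br')
 \bigl[\rho_{2,\Gamma}(\br,\br')-\rho_\Gamma(\br)\rho_\Gamma(\br')\bigr]d^3r\,d^3r' .
\end{equation}
In the argument of $I_\Gamma$, $r$ stands for $|\br-\br'|$.
The exact ensemble energy is obtained when $F+E_{xc}$ is replaced by
\begin{equation}
 X[\rho]=\inf\{\Tr h\gamma_\Gamma+I_\Gamma[1/r]:\ \rho_\Gamma=\rho\}.
 \label{X}
\end{equation}

For $\ell\ge1$, tile space with cubes of side $b$ and cut each into six
congruent tetrahedra.
Let $\langle\cdots\rangle$ be the average over all translations and rotations
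of this tiling, and over $b/\ell$ with a fixed smooth probability density
supported in $[\frac12,1]$.
Fix a smooth radial function $\zeta$, positive for $r<1$ and zero otherwise,
with $\int\zeta^2=1$.
Each tetrahedron, with indicator function $1_j$, defines a weight
$\theta_j=(1_j*\zeta^2)^{1/2}$, and $\sum_j\theta_j^2=1$. We put
\begin{equation}
 X_\ell[\rho]=\Bigl\langle\sum_j x_j\Bigr\rangle,\qquad
 x_j=\inf_\Gamma\Bigl\{\Tr h\theta_j\gamma_\Gamma\theta_j+
 I_\Gamma\Bigl[\frac{\theta_j^2(\br)\theta_j^2(\br')}{|\br-\br'|}\Bigr]\Bigr\},
 \label{Xl}
\end{equation}
where $\rho_\Gamma$ must agree with $\rho$ in some neighbourhood of the support
of $\theta_j$.
As an infimum of continuous functions, $x_j$ is upper semicontinuous in the
placement of the tetrahedron, so the average is defined.
The range of $X_\ell$ is less than $\sqrt3\,\ell+3$.

\subsection{Dynamics}

For MD we need $F_\ell$ as an explicit differentiable function.
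Take a periodic mesh of $N_g$ points whose spacing $a$ divides $\ell$, with the
seven point Laplacian and real, spin independent $W_n$.
The weight $\chi_j$ is nonzero at $N_w=(2\ell/a-1)^3$ points, and each point
lies in at most eight such windows.
Averaging $\gamma$ over spin rotations and complex conjugation changes neither
its energy nor its density.
Hence $f_j=2\min\Tr A\gamma$, where $A=\chi_jh\chi_j$ and $\gamma$ runs over
real symmetric $N_w\times N_w$ matrices with $0\le\gamma\le1$ and diagonal
$p_i=a^3\rho(\br_i)/2$.
We assume $0<p_i<1$.

Start from $\gamma^0={\rm diag}(p_i)$ and set $\gamma^{k+1}=\gamma^k+Z$.
Here $Z$ is symmetric, has zero diagonal, and solves the off-diagonal entries
of the linear equation
\begin{equation}
 \gamma^{-1}Z\gamma^{-1}+(1-\gamma)^{-1}Z(1-\gamma)^{-1}
 =\gamma^{-1}-(1-\gamma)^{-1}-t_{k+1}A
 \label{newton}
\end{equation}
at $\gamma=\gamma^k$. The parameters are
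\begin{equation}
 t_k=\frac{(1+\alpha)^k}{9A_0},\qquad \alpha=\frac1{8\sqrt\nu},\qquad
 \nu=2N_w,\qquad A_0=\sqrt{N_w}\Bigl(\frac6{a^2}+mw\Bigr).
\end{equation}
After $N_s$ steps we put $\widehat F_\ell=2\sum_j\Tr A_j\gamma_j^{N_s}$.
This is a rational function of the mesh values of $\rho$, and it satisfies
\begin{equation}
 0\le\widehat F_\ell-F_\ell\le 64N_g/t_{N_s}.
 \label{alg}
\end{equation}

To see this, observe that Eq.~(\ref{newton}) is the Newton step for
$t\Tr A\gamma+B(\gamma)$ at fixed diagonal, where
$B=-\ln\det\gamma-\ln\det(1-\gamma)$ is a self-concordant barrier with
parameter $\nu$.
Let $\delta$ be the norm of the gradient of this function in the metric of the
inverse Hessian of $B$.
We use three standard facts \cite{nest}.
The gradient of $B$ has norm at most $\sqrt\nu$.
If $\delta<1$, a Newton step stays in $0<\gamma<1$ and reduces $\delta$ to at
most $\delta^2/(1-\delta)^2$.
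If $\delta\le1/9$, then $\Tr A\gamma$ is within
$[\nu+(\sqrt\nu+1/9)/8]/t\le2\nu/t$ of its minimum.

At $\gamma^0$ the gradient of $B$ has no off-diagonal part and its Hessian is
at least the identity.
Since $A_0$ bounds the Hilbert-Schmidt norm of $A$, we have $\delta\le1/9$ at
$t_0$.
Raising $t$ by the factor $1+\alpha$ gives
$\delta\le(1+\alpha)/9+\alpha\sqrt\nu\le1/4$, and the Newton step restores
$\delta\le1/9$.
The error in each $f_j$ is thus at most $8N_w/t_{N_s}$, and summing over
windows gives Eq.~(\ref{alg}).

An error $\epsilon$ per electron in Eq.~(\ref{alg}) therefore needs
$N_s=O(\sqrt{N_w}\ln(A_0N_g/\epsilon N_e))$ steps, whatever the density.
Solving Eq.~(\ref{newton}) by elimination, the total cost is
$O(N_gN_w^5N_s)$, which is linear in the size of the system.
No eigenvalue problem is solved, and the window matrices are discarded after
each evaluation.
All derivatives follow by reverse differentiation at a constant multiple of
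this cost \cite{bs}.

With $\widehat F_\ell$ in Eq.~(\ref{etot}) and $\tilde\rho=\sqrt\rho$ as the
variable, the dynamics of Refs.~\cite{cp,snk} reads
\begin{equation}
 \mu\ddot{\tilde\rho}=-\frac{\delta E}{\delta\tilde\rho}+2\Lambda\tilde\rho,
 \qquad M_n\ddot\bR_n=-\nabla_nE,
\end{equation}
where $\mu$ is a fictitious mass and $\Lambda$ enforces
$\int\tilde\rho^2=N_e$.
For smooth pseudopotentials and $E_{xc}$ the forces are exact gradients, so
the sum of $E$ and the two kinetic energies is conserved while $0<p_i<1$.

\section{Results and Discussion}

Table I collects the bounds derived in this section.
We first prove the two error estimates, then show that they are optimal, and
finally apply them to the ions.

\subsection{Comparison with the Kohn-Sham Energy}

{\it For every density and every geometry,}
\begin{equation}
 0\le F_\ell[\rho]-F[\rho]\le\frac{\pi^2}{8\ell^2}\,(3+4mwr_c^2)\,N_e .
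 \label{main1}
\end{equation}
{\it The same holds on the mesh, for any spacing $a$ dividing $\ell$.}

For the left inequality take any admissible $\gamma_j$ in each window, and form
\begin{equation}
 \bar\gamma=\sum_j\chi_j\gamma_j\chi_j .
 \label{glue}
\end{equation}
Then $0\le\bar\gamma\le\sum_j\chi_j^2=1$, and the density of $\bar\gamma$ is
$\sum_j\chi_j^2\rho=\rho$.
So $\bar\gamma$ is admissible in Eq.~(\ref{F}), and its energy is the sum of the
window energies. This gives $F\le F_\ell$.

Conversely, any $\gamma$ admissible in Eq.~(\ref{F}) is admissible in every
window. Hence
\begin{equation}
 F_\ell\le\Tr h\gamma+\Tr\gamma\Bigl(\sum_j\chi_jh\chi_j-h\Bigr),\qquad
 \sum_j\chi_jh\chi_j-h=-\frac12\sum_j[\chi_j,[\chi_j,h]] ,
 \label{ims}
\end{equation}
the second relation being the IMS localization formula \cite{cfks}.
Put $\sigma=\pi/2\ell$.
For any unit vector ${\bf e}$ one has
$\sum_j({\bf e}\cdot\nabla\chi_j)^2=\sigma^2$, so the kinetic part of the
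double commutator is $\frac12\sum_j|\nabla\chi_j|^2=\frac32\sigma^2$.
On the mesh, $\sum_j\chi_j(\br)\chi_j(\br')=\cos\sigma a$ for neighbouring
points.
The kinetic part then has six entries $(1-\cos\sigma a)/2a^2\le\sigma^2/4$ in
each row, and its norm is again at most $\frac32\sigma^2$.

For the nonlocal part let $\xi_j=\chi_j-\chi_j(\bR_n)$ on $B_n$ and zero
elsewhere.
Integrating along a radius shows that $S=\sum_j\xi_j^2\le\sigma^2r_c^2$.
Constants drop out of commutators, so
\begin{equation}
 \sum_j\chi_jW_n\chi_j-W_n=\sum_j\xi_jW_n\xi_j-\tfrac12(SW_n+W_nS).
\end{equation}
This operator acts within $B_n$ and has norm at most $2w\sigma^2r_c^2$.
Its expectation is at most $2w\sigma^2r_c^2\int_{B_n}\rho$.
Summing over $n$ and minimizing over $\gamma$ proves Eq.~(\ref{main1}).

No such bound is possible for the schemes of Refs.~\cite{snk,xu} at fixed
parameters, whatever kinetic functional is used with them.
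The reason is that at fixed $\rho$ they are linear in the pseudopotential.
Take $\rho=2\varphi^2$, with $\varphi\ge0$ smooth, normalized and supported in
one core, and $W=\lambda|\varphi\rangle\langle\varphi|$.
Since the kinetic energy is at least $T_W$ \cite{ho}, we have
$F(\lambda)=T_W+2\lambda$ for $\lambda\le0$.
Let $q(x)$ be the integral of $\varphi^2$ over the half space $x_1<x$.
The orbital $\varphi e^{2\pi iq}$ \cite{harr} gives the same density and is
orthogonal to $\varphi$, so $F(\lambda)\le T_W+\tau$ for all $\lambda$, with
$\tau=\int(2\pi q'\varphi)^2$.
Therefore $2F(0)-F(w)-F(-w)\ge2w-\tau$, whereas this combination vanishes for a
linear scheme.
For $w>\tau/2$ such a scheme errs by at least $(2w-\tau)/4$ at one of
$\lambda=0,\pm w$, however long its range.

\subsection{Comparison with the Exact Energy}

In this subsection $C$ denotes constants which depend only on $\zeta$ and on
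the distribution of $b/\ell$.
{\it For every density, every geometry and $\ell\ge1$,}
\begin{equation}
 0\le X_\ell[\rho]-X[\rho]\le\frac C\ell
 \Bigl\{\bigl[1+mw(1+r_c)\bigr]N_e+\int\rho^{4/3}d^3r\Bigr\}.
 \label{main2}
\end{equation}

We shall use a decomposition into balls \cite{fdl}.
Two balls of radius $s$ at distance $r$ overlap in a volume $\phi_s(r)$, with
$\phi_s''=\pi r/2$ for $r<2s$.
Differentiating three times verifies that
\begin{equation}
 K(r)=\int_0^\infty g(s)\phi_s(r)\,ds,\qquad
 g(s)=-\frac4\pi\Bigl(\frac{K''}r\Bigr)'\Big|_{r=2s},
 \label{balls}
\end{equation}
if $K$ is smooth for $r>0$ and vanishes at large $r$.
The formula also holds for $K=1/r$, with $g=1/\pi s^5$.

We begin with the left inequality in Eq.~(\ref{main2}).
Fix a tiling and admissible ensembles $\Gamma_j$ with finite total energy.
Place each in its own copy of the electron field, $\psi_j$, with different
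copies anticommuting, and take the product state.
Because $\sum_j\theta_j^2=1$, the field
\begin{equation}
 \psi(\br\alpha)=\sum_j\theta_j(\br)\psi_j(\br\alpha),
\end{equation}
where $\alpha$ is the spin, obeys the canonical anticommutation relations.
(This reverses the usual localization in Fock space \cite{lew}.)
The product state thus defines a state $\Gamma$ of $\psi$, with density matrix
$\sum_j\bar\gamma_j$, where $\bar\gamma_j=\theta_j\gamma_{\Gamma_j}\theta_j$.
Its density is $\rho$.
It is gauge invariant and has a finite mean particle number, so it is an
ensemble in Fock space \cite{br}.

In the pair density of $\Gamma$, only terms which conserve the particle number
of each copy survive.
Either all four field operators belong to one copy, or they form a direct or an
exchange pair from two copies. The direct terms cancel against $\rho\rho$,
leaving
\begin{align}
 \rho_{2,\Gamma}(\br,\br')-\rho(\br)\rho(\br')
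 ={}&\sum_j\theta_j^2(\br)\theta_j^2(\br')
 \bigl[\rho_{2,\Gamma_j}(\br,\br')-\rho(\br)\rho(\br')\bigr]\nonumber\\
 &-\sum_{j\ne k}\sum_{\alpha\alpha'}
 \bar\gamma_j(\br\alpha,\br'\alpha')\bar\gamma_k(\br'\alpha',\br\alpha).
\end{align}
By Eq.~(\ref{balls}), the Coulomb integral of each exchange product is an
integral over balls $B$, with positive weight, of
$\Tr(1_B\bar\gamma_j1_B\bar\gamma_k)\ge0$.
The last line therefore lowers the energy.
Hence $X\le\sum_jx_j$ for every tiling, and $X\le X_\ell$.

For the right inequality let $\Gamma$ come within $\epsilon$ of the infimum in
Eq.~(\ref{X}).
Any $\gamma$ admissible in Eq.~(\ref{F}) belongs to a quasi-free ensemble, for
which $I[1/r]$ is the nonpositive exchange energy. So $X\le F$.
Since $\Tr h\gamma_\Gamma\ge F$, it follows that
\begin{equation}
 I_\Gamma[1/r]\le\epsilon .
 \label{neg}
\end{equation}
Let $\Theta_0(r)$ be the probability that two points at distance $r$ lie in the
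same tetrahedron. Then
$\langle\sum_j\theta_j^2(\br)\theta_j^2(\br')\rangle$ equals
$\Theta=\Theta_0*\zeta^2*\zeta^2$.
Using $\Gamma$ in every window gives
\begin{equation}
 X_\ell-X\le\epsilon+
 \Bigl\langle\Tr\gamma_\Gamma\Bigl(\sum_j\theta_jh\theta_j-h\Bigr)\Bigr\rangle
 -I_\Gamma\Bigl[\frac{1-\Theta_0}r\Bigr]
 +I_\Gamma\Bigl[\frac{\Theta-\Theta_0}r\Bigr].
 \label{three}
\end{equation}
We bound the three terms after $\epsilon$ in turn.

Firstly, the Schwarz inequality gives
$|\nabla\theta_j|^2\le1_j*|\nabla\zeta|^2$.
Thus $\sum_j|\nabla\theta_j|^2\le C$, and this sum vanishes farther than 1 from
the faces of the tiling.
The operator $\sum_j\theta_jW_n\theta_j-W_n$ acts within $B_n$, has norm at most
$2w$, and vanishes if $\bR_n$ is farther than $1+r_c$ from the faces.
A given point lies within a distance $d$ of a face with probability at most
$Cd/\ell$.
The first term is therefore at most $C[1+mw(1+r_c)]N_e/\ell$.

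Secondly, we follow Ref.~\cite{gs}.
A tetrahedron meets its translate in a similar tetrahedron, whose edges shrink
linearly with the displacement.
So $\Theta_0$ is an average of functions $(1-r/\beta)_+^3$, with
$\ell/C\le\beta\le C\ell$.
The kernel $K=[1-(1-r/\beta)_+^3]/r$ has $K(0)=3/\beta$ and Fourier transform
\begin{equation}
 \frac{24\pi}{k^4\beta^2}\Bigl(1-\frac{\sin k\beta}{k\beta}\Bigr)\ge0 .
\end{equation}
Now $2I_\Gamma[K]+K(0)N_e$ is the mean of the quadratic form of $K$ on the
density fluctuation, and so is nonnegative.
The second term is therefore at most $CN_e/\ell$.

Thirdly, $\Theta_0$ is a fixed function of $r/\ell$ with compact support.
It is a polynomial near the origin, and the average over $b$ makes it smooth for
$r>0$.
Its Cartesian derivatives of order $k=1,\dots,4$ are thus bounded by
$Cr^{1-k}/\ell$. It follows that
\begin{equation}
 r^k\bigl|(\Theta-\Theta_0)^{(k)}(r)\bigr|\le C/\ell,\qquad k=0,1,2,3 .
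\end{equation}
For $r>4$ this is the mean value theorem, since the smoothing displaces points
by at most 2.
For $r\le4$ and $k=0$ it follows from $|\nabla\Theta_0|\le C/\ell$.
For $r\le4$ and $k\ge1$ the two functions are bounded separately, all but one
of the derivatives of $\Theta$ being placed on $\zeta^2*\zeta^2$.
Hence the weight of $(\Theta-\Theta_0)/r$ in Eq.~(\ref{balls}) obeys
$|g(s)|\le C/\ell s^5$, and the third term is at most
$C\ell^{-1}\int|J(s)|s^{-5}ds$, where $J(s)=I_\Gamma[\phi_s]$.

To estimate $J$, let $\hat N$ count the electrons in the ball of radius $s$
about ${\bf z}$, and let $\bar N$ be its mean.
Both the variance of $\hat N$ and the mean of $\hat N(\hat N-1)$ are
nonnegative, so
\begin{equation}
 J(s)=\frac12\int\Bigl[\,\overline{\hat N(\hat N-1)}-\bar N^2\Bigr]d^3z
 \ge-M(s),\qquad M(s)=\frac12\int\min(\bar N,\bar N^2)\,d^3z .
\end{equation}
As in Ref.~\cite{lsy}, write $\bar N\le us^3$, where $u({\bf z})$ is $4\pi/3$
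times the Hardy-Littlewood maximal function of $\rho$.
Then $\int\min(us^3,u^2s^6)s^{-5}ds=\frac32u^{4/3}$, and the maximal inequality
$\int u^{4/3}\le C\int\rho^{4/3}$ gives $\int Ms^{-5}ds\le C\int\rho^{4/3}$.
Finally $|J|\le J+2M$, while Eq.~(\ref{neg}) says that
$\int Js^{-5}ds\le\pi\epsilon$.
The third term is therefore at most $C(\epsilon+\int\rho^{4/3})/\ell$.
Letting $\epsilon\to0$ in Eq.~(\ref{three}) proves Eq.~(\ref{main2}).

\subsection{Optimality of the Bounds}

It suffices to take $W_n=0$.
Let $G$ be any functional of range $D$. Its terms may depend on position, on
the ions and on $N_e$ in any way.
Suppose that four densities with the same $N_e$ differ only within regions more
than $D$ apart, and that in each region the pair $\rho_A,\rho_B$ coincides with
the pair $\rho_+,\rho_-$ in some order.
Each term of $G$ sees at most one region, so
\begin{equation}
 G[\rho_A]+G[\rho_B]-G[\rho_+]-G[\rho_-]=0 .
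 \label{add}
\end{equation}
If the same combination of the reference functional has magnitude $4\Delta$,
then $G$ errs by at least $\Delta$ on one of the four densities.

{\it For one-electron densities of a fixed local shape, the largest error of $G$
as an approximation to $X$ is at least $1/[8(D+3)]$.}
This is the delocalization error of stretched H$_2^+$ \cite{mcy} in
quantitative form.
For $N_e=1$ we have $X=T_W-E_c$, because the kinetic energy is at least $T_W$,
the repulsion is nonnegative, and the orbital $\sqrt\rho$ attains both bounds.
Take four copies $\omega_1,\dots,\omega_4$ of a smooth spherical density of
radius 1 and charge $\frac12$.
Place $\omega_1,\omega_2$ at distance $d=D+3$, do the same with
$\omega_3,\omega_4$, and move the two pairs far apart.
Choose $\rho_A=\omega_1+\omega_3$, $\rho_B=\omega_2+\omega_4$,
$\rho_+=\omega_1+\omega_2$ and $\rho_-=\omega_3+\omega_4$.
The combination (\ref{add}) for $X$ tends to $1/2d$, which proves the claim.

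For $F$ the obstruction is present in the bulk of an ordinary insulator.
Let $H=-\frac12\nabla^2+v$, where $v$ is smooth, has the periodicity of a cubic
lattice, and has a gap $E_g>0$ above the occupied bands.
In a periodic cell of side $L$, let $P$ project on the $N_e=\bar\rho L^3$
occupied states, let $Q=1-P$, and let $\rho_0$ be the density of $P$.
For large $L$, $\rho_0$ is a Riemann sum for the density of the infinite
crystal, which is positive because the lowest Bloch state has no nodes.
So $1/\rho_0$ and the derivatives of $\rho_0$ are bounded uniformly in $L$.

{\it There is a constant $c_0>0$, depending only on the crystal, such that for
all large $D$ there are arbitrarily large cells in which every $G$ of range $D$
obeys}
\begin{equation}
 |G[\rho]-F[\rho]|\ge c_0N_e/D^2
 \label{main3}
\end{equation}
{\it for some smooth density with $N_e$ electrons and
$|\rho-\rho_0|=O(1/D)$ everywhere.}

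The idea is that a uniform polarization is invisible in the bulk density
\cite{ggg}.
Put ${\cal E}[\rho]=F[\rho]+\int v\rho-\Tr HP\ge0$.
The combination (\ref{add}) is the same for ${\cal E}$ as for $F$.
Let $d$ be the smallest multiple of the lattice constant exceeding $D+4$.
Take $L=2Md$ and mark the planes $x=kd$, $k=1,\dots,2M$.
Let $\eta(x)$ equal $+1$ and $-1$ on alternate slabs, with a fixed smooth
monotone transition within distance 1 of each plane.

Let $\Phi_t$ be the flow of the velocity field $\eta\hat{\bf x}/\rho_0$, for
$|t|\le\min\rho_0$, so that no point moves by more than 1.
Let $\rho_\pm$ be the result of transporting $\rho_0$ for times $\pm t$, with
$t>0$. Then $|\rho_\pm-\rho_0|=O(t)$.
The current $\eta\hat{\bf x}$ has no divergence away from the transitions, so
$\rho_\pm=\rho_0$ outside layers of half width 2 about the planes.
A charge $tL^2$ crosses the middle of each slab.
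Each layer therefore gains $2tL^2$ electrons in one of $\rho_\pm$ and loses as
many in the other.

Transporting the occupied orbitals $\psi_i$ by the flow preserves their
orthonormality and gives the energy
\begin{equation}
 \sum_i\int\Bigl[\tfrac12\bigl|({\cal J}_t^T)^{-1}
 \bigl(\nabla\psi_i-\tfrac12\psi_i\nabla\ln\det{\cal J}_t\bigr)\bigr|^2
 +v(\Phi_t(\br))\,|\psi_i|^2\Bigr]d^3r,
\end{equation}
where ${\cal J}_t$ is the Jacobian matrix of $\Phi_t$.
This energy has its minimum $\Tr HP$ at $t=0$.
Its second derivative is at most $2C_0N_e$, with $C_0$ independent of $L$ and
$d$, because the velocity field has uniformly bounded derivatives and the
kinetic energy per electron is bounded. Hence
\begin{equation}
 {\cal E}[\rho_\pm]\le C_0t^2N_e .
 \label{cheap}
\end{equation}

Now form $\rho_A$ by choosing from $\rho_\pm$ the profile with excess charge in
layers $1,\dots,M$, and the profile with a deficit in the other layers.
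Form $\rho_B$ by the opposite choices.
Both have $N_e$ electrons, and Eq.~(\ref{add}) applies.
With $V=\sin(2\pi x/L)$ we have, as $L\to\infty$ at fixed $d$,
\begin{equation}
 \int V(\rho_A-\rho_0)=2tL^2\sum_{k=1}^{2M}\Bigl|\sin\frac{\pi k}M\Bigr|+O(L^2)
 =\frac{4tL^3}{\pi d}+O(L^2).
 \label{test}
\end{equation}
Let $0\le\gamma\le1$ have density $\rho_A$, and put
$y=\Tr Q\gamma Q+\Tr P(1-\gamma)P$.
Measuring energies from the middle of the gap gives
$\Tr H(\gamma-P)\ge E_gy/2$.
Splitting $\gamma-P$ into blocks gives
\begin{equation}
 \Tr V(\gamma-P)\le y+2\|QVP\|_2\|Q\gamma P\|_2 ,
\end{equation}
where $\|\cdot\|_2$ is the Hilbert-Schmidt norm.
Here $\|Q\gamma P\|_2^2\le N_e$, and the $f$-sum rule yields
$E_g\|QVP\|_2^2\le\frac12\int\rho_0|\nabla V|^2=O(N_e/L^2)$.
The last term is thus $O(L^2)$, and Eq.~(\ref{test}) implies
\begin{equation}
 {\cal E}[\rho_A]\ge\frac{2E_gt}{\pi d\bar\rho}\,N_e-O(L^2).
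 \label{dear}
\end{equation}
The same holds for $\rho_B$, with $-V$ in place of $V$.
Choose $t=E_g/\pi d\bar\rho C_0$, which is allowed for large $D$.
By Eqs.~(\ref{cheap}) and (\ref{dear}), the combination (\ref{add}) for $F$ is
at least $2E_g^2N_e/\pi^2\bar\rho^2C_0d^2-O(L^2)$.
This proves Eq.~(\ref{main3}).

The exponential decay of the density matrix of an insulator is therefore not
inherited by its density functional.
Equation (\ref{main3}) applies to every semilocal functional, and to every
learned functional that sums terms with a finite receptive field.
It does not apply to kernels with infinite tails, such as that of
Ref.~\cite{hc}.

\subsection{Geometries, Free Energies and Forces}

Let $U(\bR)$ be the BO energy obtained by minimizing over $\rho$ with $F$ or
$X$, and $U_\ell(\bR)$ that obtained with $F_\ell$ or $X_\ell$.
For $X$ this is the ensemble energy, which is the convex hull in electron number
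of the ground state energies \cite{pplb}.
The remaining terms of Eq.~(\ref{etot}) are common to both, so
\begin{equation}
 0\le U_\ell(\bR)-U(\bR)\le\Delta .
 \label{bo}
\end{equation}
In the KS case $\Delta$ is the right side of Eq.~(\ref{main1}), increased by
that of Eq.~(\ref{alg}) if $\widehat F_\ell$ is used.
In the exact case it is the right side of Eq.~(\ref{main2}) at the ground state
density, maximized over the geometries considered.
Neither convexity of $E_{xc}$ nor uniqueness of the minimizer is needed.

Inserting Eq.~(\ref{bo}) in the classical partition function shows that the
ionic free energy is overestimated by at most $\Delta$, at every temperature.
Next, let $b(\bR)$ be a bondlength or lattice constant with equilibrium value
$b_0$, and suppose that $U\ge\min U+\frac12\kappa(b-b_0)^2$ on the geometries
searched.
A minimizer of $U_\ell$ has $U\le\min U+\Delta$, and hence
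\begin{equation}
 |b-b_0|\le\sqrt{2\Delta/\kappa}.
\end{equation}
In the KS case this is $O(1/\ell)$, so the 2\% of Ref.~\cite{snk} is replaced
by any prescribed tolerance.
For a lattice constant $\kappa$ is proportional to $N_a$, and the bound does not
depend on the size of the system.

Forces require some smoothness of the KS surface.
Assemble $\bar\gamma$ by Eq.~(\ref{glue}) at the minimizing density, and hold it
fixed.
Let $Y({\bf u})\ge0$ be the excess of its KS energy over $U$ when the ions are
displaced by ${\bf u}_n$.
Then $Y(0)\le\Delta$, and ${\bf g}_n=\nabla_nY(0)$ is, up to sign, the error in
its Hellmann-Feynman force on ion $n$.
Suppose that
$Y({\bf u})\le Y(0)+\sum_n({\bf g}_n\cdot{\bf u}_n+\frac12\kappa'u_n^2)$
whenever all $u_n\le u_0=(2\Delta/\kappa'N_a)^{1/2}$.
Displacing each ion by $u_0$ against ${\bf g}_n$ and using $Y\ge0$ gives
\begin{equation}
 \frac1{N_a}\sum_n|{\bf g}_n|\le\sqrt{2\kappa'\Delta/N_a}.
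\end{equation}

\section{Conclusion}

We have shown that nonlocal pseudopotentials can be included in density based
MD with a controlled error, for metals as well as insulators.
To reach an error $\epsilon$ per electron uniformly in the density, a range of
order $\epsilon^{-1/2}$ is necessary and sufficient for the KS functional.
For the exact ensemble functional, with the Hartree term separated and
$\int\rho^{4/3}/N_e$ bounded, the corresponding range is of order
$\epsilon^{-1}$.

These are worst case statements, and we report no numerical tests.
The kinetic part of the bound (\ref{main1}) is still 0.25 eV per electron at
$\ell=20$ a.u., and the recursion (\ref{newton}) has a very large prefactor.
We therefore claim no gain in speed over existing programs.
The operation count refers to one evaluation of $\widehat F_\ell$ and its
derivatives, not to the minimization over $\rho$, and we have no efficient
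algorithm for $X_\ell$.
The window terms $f_j$ do not depend on the size of the system, which makes them
natural targets for cheaper fitted forms.
Any uniform error of such a fit simply adds to the bound (\ref{main1}).

\newpage

\noindent TABLE I. Worst case error per electron for functionals of range $D$
(atomic units).
The first row refers to the two-electron example of Sec.~III\,A.
The constant $C'$ depends on $m$, $w$, $r_c$ and $\int\rho^{4/3}/N_e$.

\begin{center}
\begin{tabular}{lll}\hline\hline
Functional & Reference & Error \\ \hline
Linear in $W_n$ \cite{snk,xu}, any range\qquad\null & KS & $\ge(2w-\tau)/8$ \\
$F_\ell$ & KS & $\le3\pi^2(3+4mwr_c^2)/2D^2$ \\
Any of range $D$ & KS & $\ge c_0/D^2$ \\
$X_\ell$ & exact\qquad\qquad\null & $\le C'/D$ \\
Any of range $D$ & exact & $\ge1/[8(D+3)]$ \\ \hline\hline
\end{tabular}
\end{center}

\end{document}
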